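\documentclass[reqno,12pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,a4}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\St}{\mathcal{P}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\MT}{\mathrm{MTSO}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Diff}{\mathrm{Diff}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Mod $p$ characteristic classes of manifold bundles]
{Mod $p$ characteristic classes of even-dimensional manifold bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

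\begin{abstract}
  The cohomology of the infinite loop space $\Omega^\infty_0\MT(2n)$
  provides characteristic classes of bundles of oriented
  $2n$-manifolds.  Galatius computed it with $\F_p$ coefficients for
  $n=1$.  We determine the mod $p$ homology algebra for every $n$ and
  every odd prime $p$.  It is free commutative, and we count its
  generators.  The cohomology is generated by classes of the
  Becker--Gottlieb transfer and classes of the cobordism class of the
  projection.  We also decide which generalised Miller--Morita--Mumford
  classes vanish mod $p$.  In particular we obtain the stable mod $p$
  homology of the diffeomorphism groups of $\#^g S^2\times S^2$ and
  $\#^g S^3\times S^3$, relative to a disc.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\pi:Z\to Y$ be a smooth bundle of closed oriented $2n$-manifolds,
equipped with a map from $Z$ to a fixed space $X$.  The
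Pontryagin--Thom construction turns these data into a map
\begin{equation*}
  \alpha: Y\to \Omega^\infty M_n, \qquad M_n=\MT(2n)\wedge X_+,
\end{equation*}
where $\MT(d)$ is the Thom spectrum of the negative of the universal
bundle over $B\SO(d)$.  Cohomology classes of the base point component
$\Omega^\infty_0M_n$ therefore give characteristic classes.  For
example, if $\lambda$ is the Thom class and $c\in H^*(B\SO(2n)\times
X)$, then $c\lambda\in H^*(M_n)$ suspends to the generalised
Miller--Morita--Mumford class
\begin{equation*}
  \kappa_c\in H^{|c|-2n}(\Omega^\infty_0M_n).
\end{equation*}

Rationally the $\kappa_c$ generate the cohomology.  The mod $p$
homology of $\Omega^\infty_0\MT(2)$, which by \cite{MW} is that of the
stable mapping class group, was computed by Galatius \cite{G1}.  The
unoriented analogue is due to Randal-Williams \cite{RW}.  For $n\geq2$,
Kashiwabara and Zare \cite{KZ} split off a factor $Q_0(B\SO(2n+1)_+)$
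at odd primes, and there are calculations in low degrees, such as
\cite{GRW0}.  To our knowledge the full answer has not been found for
any $n\geq 2$ and any prime.  We find it for all $n$ and all odd primes.

Throughout, $p$ is an odd prime and (co)homology has $\F_p$
coefficients.  The space $X$ is of finite type, with $H_*(X)$
concentrated in even degrees; the main case is a point.  There are two
standard maps
\begin{equation*}
  \omega: M_n\to \Sigma^\infty(B\SO(2n)\times X)_+, \qquad
  u: M_n\to W_n=\Sigma^{-2n}\MSO\wedge X_+ .
\end{equation*}
For a bundle $\pi$, the composite $\omega\alpha$ is the
Becker--Gottlieb transfer followed by the classifying map, and
$u\alpha$ is the cobordism class of $\pi$.

\begin{thm}\label{thm:A}
  For every $n\geq1$ the map
  \begin{equation*}
    (\omega,u)_*: H_*(\Omega^\infty_0M_n)\to
    H_*\big(Q_0(B\SO(2n)\times X)_+\big)\otimes H_*(\Omega^\infty_0W_n)
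  \end{equation*}
  is injective.  Hence the images of $\omega^*$ and $u^*$ generate the
  ring $H^*(\Omega^\infty_0M_n)$, and $H_*(\Omega^\infty_0M_n)$ is a
  free graded commutative algebra.
\end{thm}

To count the generators, let $P_X$ be the Poincar\'e series of $X$ and
put
\begin{equation*}
  \sum_t h_n(t)x^t=\frac{x^{-2n}P_X(x)}{(1-x^4)(1-x^8)\cdots(1-x^{4n})},
  \qquad n\geq0 .
\end{equation*}

\begin{defn}\label{def:rec}
  The integers $b_n(j,m)$, for $n\geq0$, even $j\geq0$ and even
  $m\geq2$, and the integers $g_n(j,m)$, for $n,j\geq1$ and $m\geq2$,
  are given by $b_{-1}=0$ and
  \begin{align*}
    b_n(j,m)&=b_n(j+2,m+2)+
    \begin{cases}
      b_n(j,2k) & m=2pk,\\
      -b_{n-1}(j,2k) & m=2pk-2,\\
      0&\text{otherwise,}
    \end{cases}\\
    g_n(j,m)&=g_n(j+1,m+1)+
    \begin{cases}
      g_n(j,2k+1) & m=2pk+1,\\
      g_n(j,2k)-b_{n-1}(2\lceil j/2\rceil-2,2k) & m=2pk-1,\\
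      0&\text{otherwise.}
    \end{cases}
  \end{align*}
  Both vanish when $m-j<-2n$.  For fixed $t$ and large $j$ they take
  the values $b_n(j,j+t)=h_n(t)$ and $g_n(j,j+t)=h_n(t)+h_n(t-2n)$.
\end{defn}

These rules determine the numbers by induction on $n$, then on $m-j$,
and then downwards on $j$.

\begin{thm}\label{thm:B}
  The number of free generators of $H_*(\Omega^\infty_0M_n)$ in degree
  $m\geq1$ is $g_n(1,m+1)-g_n(1,2k+1)$ if $m=2pk$, and $g_n(1,m+1)$ if
  $2p\nmid m$.
\end{thm}

For $p=3$ and $X$ a point, the numbers of generators begin as follows.
\begin{equation*}
  \begin{array}{c|cccccccccccccccc}
    m&1&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16\\ \hline
    2n=2&0&1&1&2&0&1&1&2&0&2&2&2&1&2&3&4\\
    2n=4&0&0&1&4&0&0&1&5&0&1&2&6&0&0&4&10\\
    2n=6&0&2&1&2&0&3&1&3&0&5&2&4&0&5&3&7
  \end{array}
\end{equation*}

Galatius, Madsen and Tillmann \cite{GMT} proved that for surface
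bundles $\kappa_i$ vanishes mod $p$ exactly when $p-1$ divides $i+1$.
For odd $p$ this is the case $n=1$ of the next result.

\begin{thm}\label{thm:C}
  Let $c\in H^*(B\SO(2n)\times X)$ have degree greater than $2n$.  Then
  $\kappa_c=0$ in $H^*(\Omega^\infty_0M_n;\F_p)$ if and only if
  $c\lambda$ is a sum of classes $\St^k(c'\lambda)$ with $2k>|c'|-2n$.
\end{thm}

Through the work of Galatius and Randal-Williams these become results
on diffeomorphism groups.

\begin{cor}\label{cor:D}
  Let $N^{2n}$ be $S^4$, or $S^6$, or a closed oriented manifold with
  $n\geq2$ whose Gauss map $N\to B\SO(2n)$ is $n$-connected.  Then
  Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}, with $X$ a point,
  describe
  \begin{equation*}
    H_*\big(B\Diff(N\,\#\,g(S^n\times S^n),D^{2n});\F_p\big)
  \end{equation*}
  in the limit $g\to\infty$.  For $n\geq3$ the limit is attained in
  degrees at most $(g-3)/2$.
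\end{cor}

The proof of Lemma~\ref{lem:bracket} uses the idea behind Galatius' secondary
characteristic classes \cite{G2}.  Every $\St^s$ is nonzero on the Thom
class of $\MT(2)$, whereas instability forces it to vanish on classes
of low degree in a space, and a Toda bracket records the discrepancy.
In section~\ref{sec:sec} we evaluate such a bracket on dual
Brown--Gitler spectra, in place of the base of a surface bundle.  This
gives a statement of Kahn--Priddy type, which Whitney sum with an
oriented plane bundle carries to every even dimension.

Lemma~\ref{lem:adem} and Proposition~\ref{prop:sphere} are variants of
the calculation of the image of the circle transfer in \cite{G1}.  The
induction over deloopings in section~\ref{sec:det} is modelled on the
work of Wilson \cite{W} and Ravenel--Wilson \cite{RaW}.  We do not
treat the prime $2$, nor the manifolds $\#^gS^n\times S^n$ for
$n\geq4$, which lead to other Thom spectra.

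\section{Dual Brown--Gitler spectra}\label{sec:BG}

All spectra are $p$-local, bounded below and of finite type.  A
spectrum is \emph{spacelike} if it is a retract of a suspension
spectrum.  We use freely the description of $H_*(QY)$ by Dyer--Lashof
operations \cite[Part I]{CLM}.

A connected bicommutative Hopf algebra $A$ of finite type over $\F_p$
has a Dieudonn\'e module, which consists of finite abelian $p$-groups
$D_mA$ for $m\geq1$; see \cite{Sch} and \cite{Go}.  The functor $D_*$
is exact and faithful.  It is related to primitives and indecomposables
by natural maps
\begin{equation*}
  P_mA\hookrightarrow D_mA\twoheadrightarrow Q_mA .
\end{equation*}
Both are isomorphisms for odd $m$, and the first is an isomorphism if
$A$ is primitively generated.  If $A$ is free commutative and $\ell$
denotes length, then
\begin{equation}\label{eq:Q}
  \dim Q_mA=
  \begin{cases}
    \ell(D_mA)-\ell(D_{2k}A)& m=2pk,\\
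    \ell(D_mA)& 2p\nmid m .
  \end{cases}
\end{equation}
For a spectrum $E$ write $D_m(E)=D_mH_*(\Omega^\infty_0E)$.

Call $m\geq1$ \emph{exceptional} if $m\equiv\pm1\pmod{2p}$.  In that
case put $m'=2k$ if $m=2pk-1$, and $m'=2k+1$ if $m=2pk+1$.  Exceptional
numbers are odd, and $m'<m$ unless $m=1$.

\begin{thm}[\cite{GLM}; see also \cite{Go}, \cite{HK}]\label{thm:BG}
  There are finite spacelike spectra $T(m)$, $m\geq1$, with the
  following properties, where $G_m(E)=[T(m),E]$.
  \begin{enumerate}[(i)]
  \item $T(m)$ has cells in dimensions between $1$ and $m$.  The group
    $H_mT(m)$ is one-dimensional and generates $H_*T(m)$ under the dual
    Steenrod operations.  $T(1)=S^1$, and $T(m)$ is rationally trivial
    for $m\geq2$.
  \item There is a natural surjection $G_m(E)\to D_m(E)$.  It is an
    isomorphism if $m$ is not exceptional.
  \item There are maps $T(m+1)\to\Sigma T(m)$ such that the induced map
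    $\sigma:G_m(E)\to G_{m+1}(\Sigma E)$ covers the homology
    suspension.  If $m$ is not exceptional, the map is an equivalence.
    If $m$ is exceptional, it lies in a cofibre sequence
    \begin{equation*}
      T(m)\xrightarrow{\ \theta\ }T(m')\longrightarrow T(m+1)
      \longrightarrow\Sigma T(m).
    \end{equation*}
    For $m=1$ the map $\theta$ has degree $p$.  For $m=2pk-1$ the
    middle map sends $H_{2k}T(2k)$ isomorphically to
    $\St^k_*H_{2pk}T(2pk)$.
  \end{enumerate}
\end{thm}

For exceptional $m$ we thus have a natural exact sequence
\begin{equation}\label{eq:EHP}
  G_{m+1}(E)\xrightarrow{v}G_{m'}(E)\xrightarrow{\phi}G_m(E)
  \xrightarrow{\sigma}G_{m+1}(\Sigma E)\xrightarrow{v}G_{m'}(\Sigma E),
\end{equation}
in which $\phi(y)=y\circ\theta$.

For $x\in G_m(E)$ let $\bar x\in H_m(E)$ be the image of $x$ under
\begin{equation*}
  G_m(E)\to D_m(E)\to Q_mH_*(\Omega^\infty_0E)\to H_m(E).
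\end{equation*}
The classes $\bar x$ make up the image of $H_m(\Omega^\infty_0E)\to
H_m(E)$, which is all of $H_m(E)$ if $E$ is spacelike.  By naturality,
$\bar x$ is the image under $x_*$ of a generator of $H_mT(m)$.  Hence
$\bar x=0$ implies that $x$ induces zero in homology.

We also need Wilson's theorem \cite{W}, \cite{RaW}: the Hopf algebra
$H_*(\Omega^\infty_0\Sigma^j\BP)$ is polynomial on even-dimensional
generators if $j$ is even, and exterior on odd-dimensional primitives
if $j$ is odd.

\begin{lem}\label{lem:BG}
  \begin{enumerate}[(i)]
  \item $D_m(E)$ is naturally isomorphic to the subgroup $\sigma
    G_m(E)$ of $G_{m+1}(\Sigma E)$.
  \item For fixed $t$ and large $j$, the map $x\mapsto\bar x$ is an
    isomorphism $G_{t+j}(\Sigma^jE)\to H_t(E)$.
  \item Let $E=\Sigma^j\Sigma^\infty Y$ with $j\geq1$.  Then $v=0$ on
    $G_*(E)$, so $\phi$ is injective on $G_*(E)$.
  \item Let $W$ be a wedge of even suspensions of $\BP$.  Then
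    $G_m(\Sigma^jW)=0$ when $m+j$ is odd.
  \item Let $T$ be spacelike and $Y$ connected.  If a map
    $T\to\Sigma^\infty Y$ is onto in homology, then it is onto on
    $G_*$.
  \end{enumerate}
\end{lem}
\begin{proof}
  \emph{(i)} This is clear if $m$ is not exceptional.  Otherwise $m$ is
  odd and $G_{m+1}=D_{m+1}$, so we need the homology suspension to be
  injective on $Q_mH_*(\Omega^\infty_0E)$.  For the loop space of a
  simply connected $H$-space, the suspension is injective on
  indecomposables of odd degree \cite{Cl}.  This covers the case where
  $E$ is $0$-connected.  In general let $E'\to E$ be the $0$-connected
  cover.  Then $G_{m+1}(\Sigma E')\to G_{m+1}(\Sigma E)$ is injective,
  because the cells of $T(m+1)$ have positive dimension.

  \emph{(ii)} For large $j$ the groups $G_{m'}$ in \eqref{eq:EHP}
  vanish by connectivity, so $\sigma$ is an isomorphism.  We may thus
  assume that $t+j$ is not exceptional.  In the stable range
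  $D_{t+j}(\Sigma^jE)=H_{t+j}(\Omega^\infty\Sigma^jE)=H_t(E)$.

  \emph{(iii)} The Hopf algebra $H_*(Q\Sigma^jY)$ is primitively
  generated, and its primitives of degree at least $2$ are suspensions
  from $H_*(Q_0\Sigma^{j-1}Y)$.  So $\sigma:G_m(\Sigma^{-1}E)\to
  G_{m+1}(E)$ is onto for exceptional $m$.  Now use \eqref{eq:EHP}.

  \emph{(iv)} For even $m$ this follows from Wilson's theorem.  For odd
  $m\geq3$ we have $G_m(\Sigma^jW)=G_{m-1}(\Sigma^{j-1}W)$.  Finally
  $G_1(\Sigma^jW)=\pi_{1-j}W$.

  \emph{(v)} The image of $H_*(\Omega^\infty_0T)\to H_*(QY)$ is a
  subalgebra, closed under the operations $\beta^\epsilon Q^s$, which
  maps onto $\tilde H_*(Y)$.  By induction on degree it is all of
  $H_*(QY)$.  Hence the map is onto on $D_*$.  For exceptional $m$,
  part (i) gives an exact sequence $G_{m'}\to G_m\to D_m\to0$.  We
  conclude by induction if $m>1$, and by Nakayama's lemma if $m=1$.
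\end{proof}

\section{A secondary invariant of the Thom class}\label{sec:sec}

Put $\Lambda=\Sigma^2\MT(2)$ and $C=\Sigma^\infty\Sigma\CP^\infty_+$.
The inclusion of the bottom cell of $\Lambda$ lies in a cofibre
sequence
\begin{equation*}
  C\xrightarrow{\ \partial\ }S^0\longrightarrow\Lambda
  \longrightarrow\Sigma C .
\end{equation*}
If $e$ is the Euler class, the total Steenrod power multiplies the Thom
class $\lambda\in H^0(\Lambda)$ by $(1+e^{p-1})^{-1}$.  This gives the
formula used in \cite{G2} and \cite{GMT},
\begin{equation}\label{eq:thom}
  \St^s\lambda=(-1)^se^{s(p-1)}\lambda .
\end{equation}

Fix an even number $r\geq2$ and let $\iota\in H_{r-1}(QS^{r-1})$ be the
fundamental class.  The primitives of $H_*(QS^{r-1})$ are spanned by
the monomials
\begin{equation*}
  \beta^{\epsilon_1}Q^{s_1}\cdots\beta^{\epsilon_l}Q^{s_l}\iota,
\end{equation*}
and are graded by the length $l$.  Let $R$ be the image of the
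primitives under the map $H_*(Q\Sigma^r\CP^\infty_+)\to H_*(QS^{r-1})$
induced by $1\wedge\partial:S^{r-1}\wedge C\to S^{r-1}$.  It is closed
under the operations $\beta^\epsilon Q^s$.  Both Hopf algebras are
primitively generated, so for even $a$ we may identify $R_a$ with the
image of $G_a(S^{r-1}\wedge C)\to G_a(S^{r-1})$.

\begin{lem}\label{lem:bracket}
  If $2s\geq r$, then $R$ contains an element of the form $\beta
  Q^s\iota+(\text{terms of length at least }2)$.
\end{lem}
\begin{proof}
  Let $a=r-2+2s(p-1)$ be the degree of $\beta Q^s\iota$, and let $\eta$
  generate $H^{r-1}(S^{r-1})$.  Any $g\in G_a(S^{r-1})$ has $\bar g=0$,
  so $g^*\eta=0$.  Also $\St^s\eta=0$.  We can therefore form the Toda
  bracket
  \begin{equation*}
    h(g)=\{\St^s,\eta,g\}\subseteq H^a(T(a))=\F_p .
  \end{equation*}
  Its indeterminacy is $\St^sH^{r-2}(T(a))$.  This is zero, because
  $H^*T(a)$ is unstable and $2s>r-2$.  So $h$ is a homomorphism
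  $G_a(S^{r-1})\to\F_p$.  We evaluate it using the inclusion
  \begin{equation}\label{eq:juggle}
    g_2^*\{\St^s,\eta,g_1\}\subseteq\{\St^s,\eta,g_1g_2\},
  \end{equation}
  which holds whenever $g_1^*\eta=0$ \cite[Proposition 1.2]{Toda}.

  First let $g$ correspond to a nonzero monomial $\beta^\epsilon Q^iz$
  of length at least $2$.  Then $z$ is a primitive of some degree $d$
  with $r-1<d<a$.  Represent it by $g_1:T(d)\to S^{r-1}$; as above,
  $g_1^*\eta=0$.  The image of $H_*(\Omega^\infty T(d))$ in
  $H_*(QS^{r-1})$ contains $z$, and hence contains $\beta^\epsilon
  Q^iz$.  Since $D_*$ is exact, $g=g_1g_2$ for some $g_2:T(a)\to T(d)$.
  As $H^a(T(d))=0$, \eqref{eq:juggle} gives $h(g)=0$.

  Next let $g_1=1\wedge\partial$, whose mapping cone is
  $\Sigma^{r-1}\Lambda$.  By \eqref{eq:thom}, the bracket
  $\{\St^s,\eta,g_1\}$ contains a generator of $H^a(S^{r-1}\wedge
  C)=\F_p$.  Since $S^{r-1}\wedge C$ is spacelike, there is $g_2\in
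  G_a(S^{r-1}\wedge C)$ with $\bar g_2\neq0$.  Then $h(g_1g_2)\neq0$.
  So the element $g_1g_2\in R_a$ has a nonzero component of length less
  than $2$.  The only such monomial in degree $a$ is $\beta Q^s\iota$.
\end{proof}

\begin{lem}\label{lem:adem}
  On the homology of an infinite loop space, $\beta Q^aQ^b$ is a linear
  combination of operations $Q^c\beta Q^d$.
\end{lem}
\begin{proof}
  Induct on $a$.  If $a\leq(p-1)b$, the operation is zero for degree
  reasons.  If $a>pb$, the Adem relations express $Q^aQ^b$ by the
  operations $Q^{a+b-i}Q^i$ with $i>b$.  In the remaining case
  $s=a-(p-1)b$ satisfies $1\leq s\leq b$, and the Adem relation for
  $Q^{pb}\beta Q^s$ has the form
  \begin{equation*}
    Q^{pb}\beta Q^s=\pm\beta Q^aQ^b+\sum_{i>b}c_i\,\beta Q^{a+b-i}Q^i
    +\sum_id_i\,Q^{a+b-i}\beta Q^i .\qedhere
  \end{equation*}
\end{proof}

\begin{prop}\label{prop:sphere}
  For even $r\geq2$ and odd $m$, the map $(1\wedge\partial)_*:
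  G_m(S^r\wedge C)\to G_m(S^r)$ is onto.
\end{prop}
\begin{proof}
  The target is zero for $m=1$.  For $m\geq3$ we have $T(m)\simeq\Sigma
  T(m-1)$, so we must show that $R$ contains every monomial of the even
  degree $m-1$.  Such a monomial involves a Bockstein, because $\iota$
  has odd degree.  Using Lemma~\ref{lem:adem} to move the last
  Bockstein inwards, we write it as a combination of monomials
  $Q^J\beta Q^s\iota$ of the same length.  These vanish unless $2s\geq
  r$.  By Lemma~\ref{lem:bracket} the others lie in $R$ modulo longer
  monomials.  Only finitely many lengths occur in degree $m-1$, so
  downward induction on length finishes the proof.
\end{proof}

\begin{cor}\label{cor:KP}
  Let $T=T(2k)$ and let $m$ be odd.  Every map $T(m)\to T$ is the sum
  of a map which factors through $1\wedge\partial:T\wedge C\to T$ and
  of maps which factor through spectra $T(a)$ with $a$ odd and $a<2k$.
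\end{cor}
\begin{proof}
  Give $T$ a minimal cell structure, with skeleta $T^a$.  Then $T^0=*$,
  $T^{2k}=T$, and $S_a=T^a/T^{a-1}$ is a wedge of $a$-spheres with
  $H_a(S_a)=H_a(T)$.  We prove the claim for maps $x:T(m)\to T^a$, by
  induction on $a$.

  Since $T$ is spacelike, a basis of $H_a(T)$ is realised by a map to
  $T$ from a wedge $T_a$ of copies of $T(a)$.  This map compresses into
  $T^a$, and the composite $T_a\to S_a$ is onto in homology.

  If $a$ is odd, Lemma~\ref{lem:BG}(v) lifts the image of $x$ in
  $G_m(S_a)$ to $G_m(T_a)$.  If $a$ is even,
  Proposition~\ref{prop:sphere} lifts it to $G_m(S_a\wedge C)$, and
  Lemma~\ref{lem:BG}(v) lifts it further to $G_m(T_a\wedge C)$.  In
  either case we obtain $x'\in G_m(T^a)$ which has the required form in
  $G_m(T)$ and agrees with $x$ in $G_m(S_a)$.  Then $x-x'$ comes from
  $G_m(T^{a-1})$.
\end{proof}

\section{A detection theorem}\label{sec:det}

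In this section we fix a cofibre sequence and a map
\begin{equation*}
  F\xrightarrow{\ i\ }E\xrightarrow{\ \omega\ }\Sigma^\infty Y,
  \qquad u:E\to W,
\end{equation*}
subject to three conditions:
\begin{enumerate}[(a)]
\item $W$ is a wedge of even suspensions of $\BP$;
\item $ui$ is injective in homology;
\item $i$ extends along $F=F\wedge S^0\to F\wedge\Lambda$.
\end{enumerate}
Let $N_m(j)\subseteq G_m(\Sigma^jE)$ be the kernel of $\omega_*$, which
is also the image of $i_*$.  Condition (c) implies that
\begin{equation}\label{eq:kill}
  y\circ(1\wedge\partial)=0:T(m)\wedge C\to\Sigma^jE
  \qquad\text{for all }y\in N_m(j).
\end{equation}

\begin{thm}\label{thm:det}
  For $j,m\geq1$ the map $u_*:N_m(j)\to G_m(\Sigma^jW)$ is injective.
  In particular $N_m(j)=0$ when $m+j$ is odd.
\end{thm}
\begin{proof}
  Let $K_m(j)$ be the kernel.  We induct on $t=m-j$.  For very negative
  $t$ there is nothing to prove, since $E$ is bounded below.  Assume
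  the theorem for all smaller values of $t$.

  Suppose that $0\neq x\in K_m(j)$ with $m\geq2$.  By (b) we have $\bar
  x=0$, so Lemma~\ref{lem:BG}(ii) shows that some iterated suspension
  of $x$ is zero.  Suspension preserves $t$ and the kernels $K$.
  Replacing $x$ by its last nonzero suspension, we may assume that
  $\sigma x=0$.  Then $m$ is exceptional and $x=\phi y$ for some $y\in
  G_{m'}(\Sigma^jE)$.  By Lemma~\ref{lem:BG}(iii), $\phi\omega_*y=0$
  implies $\omega_*y=0$.  So $y\in N_{m'}(j)$.  There are three cases.

  If $j$ is odd, then $G_{m+1}(\Sigma^jW)=0$, so $\phi$ is injective on
  $G_{m'}(\Sigma^jW)$.  Hence $y\in K_{m'}(j)$, which is zero by
  induction.

  If $j$ is even and $m'$ is odd, then $G_{m'}(\Sigma^jW)=0$.  Again
  $y\in K_{m'}(j)=0$.

  If $j$ and $m'$ are both even, apply Corollary~\ref{cor:KP} to
  $\theta:T(m)\to T(m')$.  By \eqref{eq:kill}, $y$ kills the summand
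  which factors through $1\wedge\partial$.  Now let $a<m'$ be odd and
  $f:T(a)\to T(m')$.  Then $yf$ lies in $N_a(j)$, which equals $K_a(j)$
  because $G_a(\Sigma^jW)=0$.  This group is zero by induction.  So $y$
  kills the other summands too, and $x=y\theta=0$.

  Each case contradicts $x\neq0$.  It remains to treat $m=1$.  For
  $x\in K_1(j)$ we now know that $\sigma x=0$, so $x=\phi y=py$.  The
  first two cases show that $y\in K_1(j)$.  As $K_1(j)$ is a finitely
  generated $\Z_{(p)}$-module, it is zero.
\end{proof}

The theorem determines the map $v$ in \eqref{eq:EHP}.

\begin{prop}\label{prop:v}
  Let $j\geq1$, let $m$ be exceptional, and consider
  $v:G_{m+1}(\Sigma^jE)\to G_{m'}(\Sigma^jE)$.
  \begin{enumerate}[(i)]
  \item If $j$ or $m'$ is odd, then $v=0$.
  \item If $j$ and $m'$ are even, then the image of $v$ is $N_{m'}(j)$.
  \item In case \textup{(ii)}, every $y\in N_{m'}(j)$ with $\bar y=0$
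    is of the form $vx$ with $\bar x=0$.
  \end{enumerate}
\end{prop}
\begin{proof}
  The image of $v$ lies in $N_{m'}(j)$ by Lemma~\ref{lem:BG}(iii).  In
  case (i) one of the groups $G_{m+1}(\Sigma^jW)$ and
  $G_{m'}(\Sigma^jW)$ is zero.  So $u_*v=0$, and $v=0$ by
  Theorem~\ref{thm:det}.  In case (ii) we have $\phi N_{m'}(j)\subseteq
  N_m(j)=0$, so $N_{m'}(j)$ lies in the image of $v$.

  For (iii), put $T=T(m')$ and write $y=iy'$.  By (b), $\bar y'=0$, so
  $y'$ is zero in homology.  Condition (c) then gives an extension of
  $y$,
  \begin{equation*}
    \tilde y: T\wedge\Lambda\xrightarrow{y'\wedge1}
    \Sigma^jF\wedge\Lambda\to\Sigma^jE,
  \end{equation*}
  which is zero in homology.  Decompose $\theta$ as in
  Corollary~\ref{cor:KP}.  Let $T'$ be the cofibre of the resulting map
  $\bigvee T(a)\to T\to T\wedge\Lambda$, where the numbers $a<m'$ are
  odd.  Since $N_a(j)=0$, the map $\tilde y$ extends over $T'$.

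  The map $T\to T'$ kills $\theta$, so it extends over $T(m+1)$.  Let
  $x$ be the composite $T(m+1)\to T'\to\Sigma^jE$.  Then $vx=y$.  The
  cells of $T'$ outside $T\wedge\Lambda$ have dimension at most $m'$.
  Hence $H_{m+1}(T\wedge\Lambda)\to H_{m+1}(T')$ is onto, and $\bar
  x=0$.
\end{proof}

\section{Madsen--Tillmann spectra}\label{sec:MT}

We extend the notation of the introduction by $M_0=\Sigma^\infty X_+$,
with $\omega$ the identity and $u:M_0\to W_0=\MSO\wedge X_+$ the unit.
Adding a trivial plane bundle gives maps $\Sigma^{-2}M_{n-1}\to M_n$.
They commute with the maps $u$ to $\Sigma^{-2}W_{n-1}=W_n$.  Let
\begin{equation*}
  N_m(n,j)\subseteq G_m(\Sigma^jM_n)
  \quad\text{and}\quad
  B_m(n,j)\subseteq G_m(\Sigma^jW_n)
\end{equation*}
be the kernel of $\omega_*$ and the image of $u_*$, respectively.  Put
$B_m(-1,j)=0$.

\begin{lem}\label{lem:MT}
  For $n\geq0$, the spectrum $E=M_n$ with the maps $\omega$ and $u$
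  satisfies conditions \textup{(a)}, \textup{(b)} and \textup{(c)}.
  For $j\geq1$ the map $u_*$ is an isomorphism
  \begin{equation*}
    N_m(n,j)\cong B_m(n-1,j-2).
  \end{equation*}
\end{lem}
\begin{proof}
  At an odd prime $\MSO$ is a wedge of even suspensions of $\BP$.  The
  $p$-local homology of $X$ is free and concentrated in even degrees,
  so (a) holds.  For $n=0$ we have $F=*$, and the other claims are
  trivial.

  For $n\geq1$ the fibre of $\omega$ is $F=\Sigma^{-1}\MT(2n-1)\wedge
  X_+$ by \cite[Proposition 3.1]{GMTW}.  Condition (b) holds because
  $H^*(B\SO)\to H^*(B\SO(2n-1))$ is onto.

  The map $\Sigma^{-2}M_{n-1}\to M_n$ factors through a map
  $q:\Sigma^{-2}M_{n-1}\to F$, and we claim that $q$ has a section
  (compare \cite{KZ}).  For $n=1$ it is an equivalence.  For $n\geq2$
  it is the map of Thom spectra over the bundle $B\SO(2n-2)\to
  B\SO(2n-1)$, whose fibre is $S^{2n-2}$.  The Becker--Gottlieb
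  transfer of this bundle, twisted by the negative of the universal
  bundle, is a map $F\to\Sigma^{-2}M_{n-1}$.  Its composite with $q$
  multiplies homology by $\chi(S^{2n-2})=2$, and so is an equivalence.
  This proves the claim.

  Let $s$ be a section of $q$.  Whitney sum gives the extension
  required in (c):
  \begin{equation*}
    F\wedge\Lambda\xrightarrow{s\wedge1}\Sigma^{-2}M_{n-1}\wedge\Lambda
    =M_{n-1}\wedge\MT(2)\to M_n .
  \end{equation*}
  The section also shows that $N_m(n,j)$ is the image of
  $G_m(\Sigma^{j-2}M_{n-1})$.  So $u_*$ maps it onto $B_m(n-1,j-2)$,
  and injectively by Theorem~\ref{thm:det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
  By Theorem~\ref{thm:det} with $j=1$, the map $(\omega,u)$ is
  injective on $G_{m+1}(\Sigma M_n)$.  By Lemma~\ref{lem:BG}(i) it is
  injective on $D_m(M_n)$ for every $m\geq1$.  It therefore induces an
  injection of Hopf algebras, and dually a surjection in cohomology.

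  The target Hopf algebra is free commutative, by \cite{CLM} and
  Wilson's theorem.  Its even part is thus polynomial, and the even
  part of a Hopf subalgebra has no nilpotents.  By Borel's structure
  theorem the subalgebra is free commutative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
  We show that the lengths of $B_m(n,j)$ and $G_m(\Sigma^jM_n)$ obey
  the rules for $b_n(j,m)$ and $g_n(j,m)$ in Definition~\ref{def:rec}.
  Both groups are finite for $m\geq2$, and zero for $m-j<-2n$.

  The ring $H^*(B\SO(2n))$ is free on $1$ and $e$ over
  $\F_p[p_1,\dots,p_n]$ for $n\geq1$, and this subring is the image of
  $H^*(B\SO)$.  So $H_t(M_n)$ has dimension $h_n(t)+h_n(t-2n)$.  Its
  image in $H_t(W_n)$ has dimension $h_n(t)$, also when $n=0$.  By
  Lemma~\ref{lem:BG}(ii) the lengths have the prescribed values for
  large $j$.

  For the first recursion let $j\geq0$ and $m\geq2$ be even.  Then
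  $B_m(n,j)\cong B_{m+1}(n,j+1)$, and we consider
  \begin{equation*}
    \sigma:B_{m+1}(n,j+1)\to B_{m+2}(n,j+2).
  \end{equation*}
  If $m+1$ is not exceptional, this is an isomorphism.  Otherwise put
  $a=(m+1)'$.

  To find the kernel, use Lemma~\ref{lem:MT} to identify the map with
  \begin{equation*}
    \sigma:N_{m+1}(n+1,j+3)\to N_{m+2}(n+1,j+4).
  \end{equation*}
  By \eqref{eq:EHP} and Lemma~\ref{lem:BG}(iii) the kernel is $\phi
  N_a(n+1,j+3)$.  Here $\phi$ is injective by
  Proposition~\ref{prop:v}(i), so the kernel is isomorphic to
  $B_a(n,j+1)$.  If $m=2pk$, then $a=2k+1$ and this group is
  $B_{2k}(n,j)$.  If $m=2pk-2$, then $a=2k$ and it is zero by
  Lemma~\ref{lem:BG}(iv).

  To find the cokernel, let $x\in G_{m+2}(\Sigma^{j+2}M_n)$.  Since
  $vx\in N_a(n,j+2)$, Theorem~\ref{thm:det} shows that $vu_*x=0$ if and
  only if $vx=0$, that is, if and only if $x$ is a suspension.  Hence
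  the cokernel is isomorphic to $vG_{m+2}(\Sigma^{j+2}M_n)$.  By
  Proposition~\ref{prop:v} and Lemma~\ref{lem:MT} this is zero if
  $m=2pk$, and is $B_{2k}(n-1,j)$ if $m=2pk-2$.  This proves the first
  recursion.

  For the second recursion let $j\geq1$ and $m\geq2$.  If $m$ is not
  exceptional, $\sigma$ is an isomorphism.  If it is,
  \eqref{eq:EHP} gives
  \begin{equation*}
    \ell\,G_m(\Sigma^jM_n)=\ell\,G_{m+1}(\Sigma^{j+1}M_n)
    +\ell\,G_{m'}(\Sigma^jM_n)-\nu_j-\nu_{j+1},
  \end{equation*}
  where $\nu_i$ is the length of $vG_{m+1}(\Sigma^iM_n)$.  By
  Proposition~\ref{prop:v} and Lemma~\ref{lem:MT}, $\nu_i=0$ unless $i$
  is even and $m=2pk-1$, in which case $\nu_i=b_{n-1}(i-2,2k)$.  The
  even one of $j$ and $j+1$ is $2\lceil j/2\rceil$, so this is the
  second recursion.

  Finally, $v=0$ on $G_*(\Sigma M_n)$ by Proposition~\ref{prop:v}(i).
  So $\sigma:G_m(M_n)\to G_{m+1}(\Sigma M_n)$ is onto, and
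  Lemma~\ref{lem:BG}(i) gives $\ell\,D_m(M_n)=g_n(1,m+1)$.  The theorem
  follows from Theorem~\ref{thm:A} and \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
  Let $t=|c|-2n$, and let $I\subseteq H^t(M_n)$ be spanned by the
  classes $\St^kz$ with $2k>|z|$.  The cohomology of a space is
  unstable, so $I$ maps to zero in $H^t(\Omega^\infty_0M_n)$.  For the
  converse it suffices to show that every $w\in H_t(M_n)$ which
  annihilates $I$ is of the form $\bar x$ with $x\in G_t(M_n)$.

  For large $j$ there is $x\in G_{t+j}(\Sigma^jM_n)$ with $\bar x=w$.
  We show that $j$ can be lowered whenever $j\geq1$.  By
  \eqref{eq:EHP} and Proposition~\ref{prop:v}(i), $x$ is a suspension
  unless $j$ is even and $t+j=2pk$.

  In that case let $y=vx\in N_{2k}(n,j)$.  By
  Theorem~\ref{thm:BG}(iii), $\bar y$ is a multiple of $\St^k_*w\in
  H_{2k-j}(M_n)$.  This class is zero, since $\St^kH^{2k-j}(M_n)$ is
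  contained in $I$.  Proposition~\ref{prop:v}(iii) provides $x'$ with
  $vx'=y$ and $\bar x'=0$.  Then $x-x'$ is a suspension and still
  represents $w$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
  Let $B=B\Spin(2n)$ in the first two cases and $B=B\SO(2n)$ in the
  third.  The Gauss map of $N\,\#\,g(S^n\times S^n)$ lifts to an
  $n$-connected map to $B$, and the space of lifts fixed on the disc is
  contractible.  In this situation \cite{GRW2} identifies the limit of
  the homology of the classifying spaces with the homology of
  $\Omega^\infty_0$ of the Thom spectrum of the negative of the
  universal bundle over $B$.  At an odd prime this spectrum is
  $\MT(2n)$.  Since $N$ is simply connected, the stability theorem of
  \cite{GRW1} gives the stated range for $n\geq3$.
\end{proof}

\end{document}
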